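\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\renewcommand\thesection{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Quest}[equation]{Question}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\om{\omega}
\newcommand\eps{\varepsilon}
\newcommand\wt{\widetilde}
\newcommand\ddc{dd^c}

\begin{document}
\title{Shafarevich mappings and closed currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct plurisubharmonic functions on a covering $Y$ of a compact K\"ahler manifold without assuming that the covering group is linear. (i) If $Y$ carries no closed positive current of bidimension $(1,1)$ and finite mass, there are strictly plurisubharmonic functions near all compact sets. (ii) If a big class has a bounded primitive on $Y$, holomorphic convexity need only be checked near a proper subvariety; for surfaces, infinite chains of compact curves are then the only obstruction. (iii) If the K\"ahler form has primitives of sublinear growth over the compact subsets of a holomorphically convex intermediate covering, then $Y$ is Stein.
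\end{abstract}
\maketitle

\section*{Outline}
\begin{enumerate}[I.]
\item \emph{Introduction and statements of results}
\item \emph{A comparison principle for envelopes}
\item \emph{The local case}
\item \emph{The hyperbolic and mixed cases}
\item \emph{Further directions}
\end{enumerate}

\section{Introduction and statements of results}

The following question goes back to Shafarevich (cf.\ \cite{Ko95}):
\begin{equation}\label{shaf}
\text{\emph{Is the universal covering $\wt X$ of a projective manifold $X$ holomorphically convex?}}
\end{equation}
When it is, the Cartan--Remmert reduction of $\wt X$ descends to the Shafarevich mapping of $X$. Two things are now known.
\begin{enumerate}[(a)]
\item The answer is yes if $\pi_1(X)$ is nilpotent \cite{Ka97} or linear \cite{Ey04}, \cite{EKPR12}. Green, Griffiths and Katzarkov \cite{GGK22} treated quasi-projective varieties with proper period mappings, and the general linear case for open varieties is in \cite{BBT24}.
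\item The answer is no in general. There is a counterexample of dimension two \cite{OA26a}, and one of dimension four in which $\wt X$ has no compact subvariety of positive dimension \cite{OA26b}.
\end{enumerate}

In (a) the plurisubharmonic (psh) functions come from period mappings and harmonic mappings, and so from linear representations. In view of (b) one would like to know what the obstructions are, and what can replace these mappings when $\pi_1(X)$ is not linear. The last section of \cite{GGK22} asks whether some form of hyperbolicity can do so. The principle behind our results is that
\[
\text{\emph{a function that is psh up to a small exact form is close to a psh function.}}
\]

Throughout, $(X,\om)$ is a compact K\"ahler manifold of dimension $n$ and $\pi:Y\to X$ is a connected unramified covering, not necessarily Galois. We fix a smooth function $r\geq 1$ on $Y$, comparable to one plus the distance from a point, with $|dr|\leq 1$ and $\ddc r$ bounded (cf.\ \cite{Na90}). A \emph{cycle} is a non-zero closed positive current of bidimension $(1,1)$. A smooth real $1$-form $\eta$ is \emph{taming} if $(d\eta)^{1,1}\geq\om$. For example, a primitive of $\om$ is taming.

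Our first result involves no hypothesis on the fundamental group.

\begin{thma}
If $Y$ carries no cycle of finite mass, then every compact subset of $Y$ has a neighborhood on which there is a smooth strictly psh function.
\end{thma}

By duality, the obstruction to such a function is a compactly supported positive current that is $\ddc$-closed (cf.\ \cite{Si18}). Such a current need not annihilate exact forms, so it is hard to exclude by topology. The content of Theorem A is that it forces the existence of a \emph{closed} current.

\begin{Cor}\label{npc}
The conclusion of Theorem A holds if $Y$ has a taming form with $|\eta|=O(r)$. In particular it holds for $\wt X$ if $X$ is homotopy equivalent to a compact Riemannian manifold of non-positive sectional curvature.
\end{Cor}

For global statements we need more. Following Gromov \cite{Gr91}, a class $[\alpha]\in H^2(X,\R)$ is \emph{hyperbolic on $Y$} if $\pi^*\alpha$ has a bounded primitive. An \emph{infinite chain} is a connected non-compact analytic curve all of whose irreducible components are compact.

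\begin{thmb}
Assume that some class that is hyperbolic on $Y$ has a big $(1,1)$-part. Then there is a proper analytic subset $\Sigma\subset X$ with the following properties.
\begin{enumerate}[{\rm (i)}]
\item There is a psh function $f:Y\to[-1,0)$, continuous outside $\pi^{-1}(\Sigma)$, that tends to $0$ at infinity in $Y\setminus\pi^{-1}(V)$ for every neighborhood $V$ of $\Sigma$.
\item If $\pi^{-1}(V)$ is holomorphically convex for one neighborhood $V$ of $\Sigma$, then $Y$ is holomorphically convex.
\item If $n=2$, then $Y$ is holomorphically convex if, and only if, it contains no infinite chain.
\end{enumerate}
\end{thmb}

The hypothesis holds for the weakly K\"ahler hyperbolic manifolds of \cite{BDET24}, and we do not need the class to be nef or of type $(1,1)$. The manifold $X$ may contain rational curves and abelian varieties. Part (i) is a psh form of the generic convexity proposed in \cite{BdO06}. Here is a consequence whose hypotheses are purely topological.

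\begin{Cor}\label{relhyp}
Let $X$ be a compact K\"ahler surface with $\pi_2(X)=0$. Assume that $\pi_1(X)$ is hyperbolic relative to subgroups $P_1,\dots,P_k$, and that the image of $\bigoplus H_2(P_i,\R)$ in $H_2(X,\R)$ is negative definite. Then $\wt X$ is Stein.
\end{Cor}

Nothing else is assumed about the groups $P_i$.

The last result combines this method with the functions supplied by Hodge theory, and it allows unbounded primitives.

\begin{thmc}
Let $Y\to Y'\to X$ be coverings such that $Y'$ has a smooth psh exhaustion function. Assume that on the inverse image in $Y$ of each relatively compact open subset of $Y'$ there is a taming form with $|\eta|=o(r)$. Then $Y$ is Stein.
\end{thmc}

Taking $Y'=X$, we see that $Y$ is Stein as soon as $\om$ has a primitive of growth $o(r)$. Taking for $Y'$ a covering from (a) gives the

\begin{Cor}\label{mixed}
Let $X$ be a projective manifold with a K\"ahler form that is exact on $\wt X$, for instance an aspherical one. Assume that there is a representation $\rho:\pi_1(X)\to{\rm GL}_N(\C)$ such that each finitely generated subgroup of $\ker\rho$ lies in a word hyperbolic subgroup of $\pi_1(X)$. Then $\wt X$ is Stein.
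\end{Cor}

Gromov's K\"ahler hyperbolic manifolds are the simplest instance of both Theorem B and Theorem C. We do not settle the conjecture of \cite{LMW21} that $\wt X$ is Stein for every aspherical projective manifold. For primitives of linear growth we obtain only Corollary \ref{npc}.

All three theorems follow from one estimate, Proposition \ref{main}. Theorem A is proved in Section III, and Theorems B and C in Section IV. Section V explains where the method stops.

\section{A comparison principle for envelopes}

We set $d^c=i(\bar\partial-\partial)$ and $\om_u=\om+\ddc u$. Completing the square gives, for a smooth function $f$ and a real $1$-form $\zeta$,
\begin{equation}\label{square}
\bigl(df\wedge(d^cf+\zeta)\bigr)^{1,1}\geq-|\zeta|^2\om .
\end{equation}
We use the Bedford--Taylor calculus \cite{BT76} for continuous quasi-psh functions only. By \cite{Ri68} such a function is a locally uniform limit of smooth ones with almost the same lower bound for $\ddc$, and wedge products converge under such limits.

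Each $x\in Y$ is the center of a coordinate ball $B_x=\{|z|<4\}$ in which $\om$ is comparable to the Euclidean metric and has bounded derivatives, uniformly in $x$. We call a function $f$ on $Y$ \emph{$L$-regular} if
\[
|f|\leq L,\qquad |f(x)-f(y)|\leq L/t\quad\text{whenever } t\geq1\text{ and } d(x,y)\leq e^{-t}.
\]
Fix a cut-off function $\chi_0$ supported in $\{|z|<1\}$ and equal to $1$ on $\{|z|\leq\frac12\}$. For $t\geq1$ put
\[
\ell_{x,t}=\chi_0(z)\max(\log|z|,-t),
\]
extended by zero outside $B_x$. It takes values in $[-t,0]$ and has Lipschitz constant $O(e^t)$, so it is $O(t^2)$-regular. Moreover $\ddc\ell_{x,t}\geq-C_0\om$, with $C_0\geq1$ independent of $x$ and $t$.

\medbreak\noindent\emph{The envelopes.} We fix
\begin{itemize}
\item a compact set $K_0\subset Y$ and a smooth function $0\leq\chi\leq1$ supported in $K_0$;
\item a psh function $\Psi$ equal to $-1$ on $K_0$. It is either the constant $-1$, or $\max(\Psi'-c,-1)$ with $\Psi'$ the pull-back of a smooth psh exhaustion of an intermediate covering.
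\end{itemize}
Non-constant $\Psi$ is needed only for Theorem C. Note that $\Psi$ is bounded and Lipschitz within any bounded distance of $\{\Psi\leq2\}$. We write $\Psi_+=\max(\Psi,0)$.

The variable data are numbers $0<\sigma\leq1$ and $1\leq a\leq L$ with $L\geq2$, and an $L$-regular function $G_0$ supported in $K_0$ with $-a\leq G_0\leq0$. In this section the positive constants $C,c$ do not depend on the variable data. Set
\[
g=1-(1-\sigma)\chi,\qquad G=G_0+a\Psi_+,
\]
and define the \emph{envelope}
\[
u=\sup\{v\text{ quasi-psh}:\ g\om+\ddc v\geq0,\ v\leq G\}.
\]
Since $G$ is continuous, $u$ is itself one of the competitors. So is $a\Psi$. Hence $u=G$ where $\Psi\geq0$, and $-a\leq u\leq0$ elsewhere. Since $\sigma\leq g\leq1$ we have $\om_u\geq0$.

\begin{Lem}\label{env}
Let $L'=CL^2/\sigma$.
\begin{enumerate}[{\rm (i)}]
\item $u-a\Psi_+$ is $L'$-regular and has compact support.
\item On $\{u<G\}$ we have $\om_u^n\leq n(1-g)\,\om\wedge\om_u^{n-1}$.
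\item If $u(x)\leq-1$, then $u\leq-c/L'$ on the ball of radius $c/L'$ about $x$.
\item The set $\{u\leq-1\}$ is covered by $(L')^C$ unit balls.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Let $\theta$ be a cut-off function on $\R$ equal to $1$ on $[-1,1]$. For large $R$ the function $-a\theta(r/R)$ is a competitor. Therefore $u\geq\max(0,a\Psi)=G$ outside a compact set.

For regularity we use the gluing of B{\l}ocki and Ko{\l}odziej \cite{BK07}. We may assume that $t$ is large, and we work over $\{\Psi<2\}$. Choose a locally finite family of balls $B_{x_j}$ whose subsets $\{|z|<1\}$ cover $Y$. On $B_{x_j}$ the function $\hat u=u+C|z|^2$ is psh and has oscillation $O(L)$. For $|z|<2$ put
\[
u_j(z)=\sup_{|h|\leq Ce^{-t}}\hat u(z+h)-C|z|^2 .
\]
Then $u_j$ is continuous and $g\om+\ddc u_j\geq-Ce^{-t}\om$. The supremum of $\hat u$ over a ball of radius $e^s$ is convex and increasing in $s\leq 0$, so its slope near $s=-t$ is $O(L/t)$. Thus changing the radius by a bounded factor changes $u_j$ by $O(L/t)$, and $|u_j-u_k|\leq CL/t$ on overlaps.

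Let $\chi_j$ be a cut-off equal to $1$ on $\{|z|\leq1\}$ and supported in $\{|z|<2\}$. For $C'$ large, $v=\max_j(u_j+C'L\chi_j/t)$ satisfies
\[
g\om+\ddc v\geq-\frac{CL}{t}\om,\qquad
\sup_{d(x,y)\leq e^{-t}}u(y)-\frac{CL}t\leq v(x)\leq G(x)+\frac{CL}t .
\]
Let $\eps=CL/(\sigma t)$. If $\eps\geq1$ there is nothing to prove. Otherwise $v'=(1-\eps)v-CL\eps$ satisfies $g\om+\ddc v'\geq0$ and $v'\leq G$. The function $\max(v',a\Psi)$ equals $a\Psi$ on $\{0\leq\Psi<2\}$, so it extends to a competitor on $Y$. Hence $u(x)\geq u(y)-CL\eps$ when $d(x,y)\leq e^{-t}$, and (i) follows.

(ii) On a small ball in $\{u<G\}$ solve $(g\om+\ddc h)^n=0$ with boundary values $u$. There is a continuous solution and it satisfies $h\geq u$, by \cite{BT76} when $\sigma=1$ and by \cite{KN15} for the Hermitian form $g\om$ in general. By the maximum principle $h\leq G$ if the ball is small, so $h=u$. Now expand $\om_u^n$ and $\om_u^{n-1}$ using $\om_u=(g\om+\ddc u)+(1-g)\om$, and compare coefficients.

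(iii) We have $\Psi(x)\leq-1/a$. So $u\leq0$ on $\{|z|\leq\delta\}\subset B_x$, where $\delta=c/L'$. The function $M(s)=\sup_{|z|\leq e^s}\hat u$ is convex, $M(\log\delta)\leq C\delta^2$, and $M(-CL')\leq-\frac14$ by (i). Consequently
\[
M(\log\delta-1)\leq C\delta^2-\frac1{4CL'},
\]
which gives (iii) when $c$ is small.

(iv) By (ii), the restriction of $\om_u^n$ to the relatively compact set $\{u<0\}$ is carried by $K_0$. The comparison principle and the Chern--Levine--Nirenberg inequality give
\[
\int_{\{u<0\}}\om^n\leq\int_{\{u<0\}}\om_u^n\leq CL^n .
\]
By (iii) this bounds the size of a $1$-separated subset of $\{u\leq-1\}$.
\end{proof}

The next statement bounds $u$ from below by functions that need not be competitors. Their failure only has to be compensated by an exact form.

\begin{Prop}\label{main}
Let $v\leq G$ be such that $v-a\Psi_+$ is $L$-regular. Assume that on $U=\{v>u+1\}$ the function $v$ is quasi-psh and
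\begin{equation}\label{sub}
\om_v+(d\eta)^{1,1}\geq\Bigl(n(1-g)+\frac14\Bigr)\om ,
\end{equation}
where $\eta$ is a smooth $1$-form on $U$ with $|\eta|\leq\Lambda$, $\Lambda\geq1$. Then
\[
u\geq v-C\Lambda^2\log(L/\sigma)\qquad\text{on }Y.
\]
\end{Prop}

The proof combines Gromov's use of a bounded primitive with an iteration over level sets in the manner of De Giorgi and Ko{\l}odziej \cite{Kol98}. Monge--Amp\`ere masses of the level sets of $v-u$ decay exponentially. On the other hand a ball of radius $e^{-t}$ can carry mass $t^{-n}$, so the very weak continuity in Lemma \ref{env} suffices for a pointwise bound.

\begin{proof}
On $U$ we have $u<G-1$. Hence $U$ is relatively compact and lies in $\{u\leq-1\}$. We may assume that $v-u$ has a maximum $D>4$, attained at a point $x$. Take $t=CL'$ so that $v-u\geq D-1$ on $\{|z|\leq e^{-t}\}\subset B_x$, and put
\[
\varphi=\frac{\ell_{x,t}}{8C_0t},\qquad \beta=\frac\om4+\ddc\varphi,\qquad w=v-u-2+\varphi .
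\]
Then $\beta$ is closed, $\beta\geq\om/8$, and $\{w\geq0\}$ is a compact subset of $U$.

Let $T$ be a closed positive $(n-1,n-1)$-current, and let $H$ be a smooth increasing function that vanishes on $(-\infty,0]$. If $w$ were smooth we would have
\[
d\bigl(H(w)(d^cw+\eta)\bigr)=H(w)(\ddc w+d\eta)+H'(w)\,dw\wedge(d^cw+\eta),
\]
and Stokes' theorem together with \eqref{square} would give
\[
\int H(w)(\ddc w+d\eta)\wedge T\leq\Lambda^2\int H'(w)\,\om\wedge T .
\]
Since $w$ is a difference of continuous quasi-psh functions on $U$, this inequality holds by approximation. Inserting \eqref{sub} and $\om\leq8\beta$ we obtain
\begin{equation}\label{step}
\int H(w)\,\beta\wedge T\leq\int H(w)\bigl(\om_u-n(1-g)\om\bigr)\wedge T+8\Lambda^2\int H'(w)\,\beta\wedge T .
\end{equation}

For $s\geq0$ and $1\leq j\leq n$ set
\[
m_j(s)=\int_{\{w>s\}}\om_u^{n-j}\wedge\beta^j .
\]
Let $h=64\Lambda^2$, and let $H$ increase from $0$ to $1$ on $[s,s+h]$ with $H'\leq2/h$. Apply \eqref{step} to $T=\om_u^{n-j}\wedge\beta^{j-1}$. For $j=1$ the first term on the right is non-positive by Lemma \ref{env}(ii). For $j\geq2$ it is at most $m_{j-1}(s)$. Thus
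\[
m_1(s+h)\leq\tfrac14m_1(s),\qquad m_j(s+h)\leq m_{j-1}(s)+\tfrac14m_j(s)\quad(j\geq2).
\]
It follows that $m=\sum4^{-j}m_j$ satisfies $m(s+h)\leq\frac12m(s)$.

By Lemma \ref{env}(iv) and the Chern--Levine--Nirenberg inequality on each unit ball, $m(0)\leq(L')^C$. On the other hand $w\geq D-4$ on $\{|z|\leq e^{-t}\}$, where $(\ddc\varphi)^n$ has mass $ct^{-n}$. So $m(s)\geq ct^{-n}$ for $s<D-4$. Comparing these bounds gives $D\leq4+Ch\log L'$.
\end{proof}

\section{The local case}

We begin with a duality argument in the style of Sullivan \cite{Su76}.

\begin{Lem}\label{hb}
Assume that $Y$ has no cycle of finite mass. For every continuous function $b$ with compact support there is a smooth compactly supported $1$-form $\eta$ with $(d\eta)^{1,1}\geq(b-\frac14)\om$.
\end{Lem}

\begin{proof}
Consider the Banach space of continuous real $(1,1)$-forms that tend to zero at infinity. Its dual consists of the real currents of bidimension $(1,1)$ and finite mass. The forms $\gamma$ with $\gamma>(b-\frac14)\om$ make up a non-empty open convex set $A$. If $A$ contained no $(d\eta)^{1,1}$, the Hahn--Banach theorem would give a current $T\neq0$ of finite mass that vanishes on every $(d\eta)^{1,1}$ and is non-negative on $A$. Then $T$ is closed. It is positive because $A$ is stable under adding semi-positive forms.
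\end{proof}

\begin{proof}[Proof of Theorem A]
Let $K$ be compact. Choose $\chi$ equal to $1$ on every $B_x$ with $x\in K$, let $K_0$ be its support, and take $\Psi=-1$. Let $N\geq1$ be a number to be fixed later, let $x\in K$, and write $\ell=\ell_{x,t}$ with $t$ large. All constants will be independent of $x$ and $t$. We apply Proposition \ref{main} twice.

First let $u_1$ be the envelope of $G=2N\ell$ with $\sigma=1$. Lemma \ref{hb} with $b=2NC_0\chi$ shows that $v=G$ satisfies \eqref{sub}. Hence
\begin{equation}\label{first}
2N\ell-C_N\log t\leq u_1\leq2N\ell .
\end{equation}
We have no control of $C_N$, but none is needed.

Next let $u$ be the envelope of $G=N\ell$ with $\sigma=e^{-4nt}$, and take $v=u_1/2$. This function is $CN^2t^4$-regular and $\om_v\geq\om/2$. So \eqref{sub} holds with the form given by Lemma \ref{hb} for $b=n\chi$, and this form \emph{does not depend on $N$}. Proposition \ref{main} and \eqref{first} give
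\[
N\ell-C_1t\leq u\leq N\ell\qquad\text{for }t\geq t(N),
\]
with $C_1$ independent of $N$. We now fix $N=C_1+1$.

On $\{|z|\leq e^{-t}\}$ we have $u\leq-Nt$, while on $\{|z|=\frac12\}$ we have $u\geq-C_1t-N$. For $t$ large we may therefore define a continuous function $u_x$ by replacing $u$ on $\{|z|<\frac12\}$ with
\[
\max\bigl(u,\ |z|^2-Nt+1\bigr).
\]
It satisfies $\ddc u_x\geq-\sigma\om$ in the interior of $\{\chi=1\}$, and $\ddc u_x\geq c\om$ on $\{|z|<e^{-t}\}$.

Cover $K$ by at most $Ce^{2nt}$ of these small balls. On their union, the sum of the corresponding $u_x$ satisfies
\[
\ddc\sum u_x\geq(c-Ce^{2nt}\sigma)\,\om=(c-Ce^{-2nt})\,\om .
\]
For $t$ large it is strictly psh, and it can be smoothed by \cite{Ri68}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{npc}]
Let $T$ be a cycle of finite mass, and let $\theta$ be a cut-off function as above. Then
\[
\int\theta(r/R)\,\om\wedge T\leq-\int d\bigl(\theta(r/R)\bigr)\wedge\eta\wedge T\leq C\int_{\{r\geq R\}}\om\wedge T .
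\]
Letting $R\to\infty$ gives $T=0$, a contradiction. On the universal covering of a compact non-positively curved manifold, the pull-back of a closed $2$-form has a primitive of linear growth (\cite{CX01}, \cite{JZ00}). This property passes to $X$ through a smooth homotopy equivalence.
\end{proof}

\section{The hyperbolic and mixed cases}

In this section $\sigma=1$. Fix $x\in Y$, let $K_0$ be the closure of $B_x$, and let $\Psi$ be as in Section II. For $t\geq2C_0$ and $a=2^kt/C_0$, $k=0,1,\dots$, let $u_a$ be the envelope of
\[
G=a\bigl(\ell_{x,t}/t+\Psi_+\bigr),\qquad\text{and put } f_a=u_a/a .
\]
Lemma \ref{env} applies with $L=Ca^2$ and $L'=Ca^4$. We have $\ddc f_a\geq-\om/a$ and $\Psi\leq f_{2a}\leq f_a$. Hence the $f_a$ decrease to a psh function $f$, which equals $-1$ near $x$.

For the first value of $a$ the obstacle $G$ is itself a competitor, so
\begin{equation}\label{start}
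f_a=\ell_{x,t}/t+\Psi_+\qquad\text{when }a=t/C_0 .
\end{equation}
Both proofs consist of estimating $f_a-f$, with constants independent of $t$. To obtain strictly psh functions we use the following remark.
\begin{equation}\label{well}
\parbox{5.4in}{If $f$ is continuous and $f>-\frac12$ near a sphere $\{|z|=\delta\}\subset B_x$ with $\delta\leq1$, then replacing $4f+4$ by $\max(4f+4,|z|^2+\frac12)$ inside the sphere gives a psh function $p_x\geq0$ on $Y$ that is strictly psh near $x$.}
\end{equation}

\begin{proof}[Proof of Theorem B]
Take $\Psi=-1$. Represent the given class by a harmonic form $\alpha$, so that $\alpha^{1,1}$ is closed, and write $\pi^*\alpha=d\eta$ with $\eta$ bounded. After rescaling $\alpha$, Demailly's approximation theorem \cite{De92} gives a quasi-psh function $\psi\leq0$ on $X$ such that
\[
\alpha^{1,1}+\ddc\psi\geq\om,
\]
the set $\Sigma=\{\psi=-\infty\}$ is analytic, and $e^\psi$ is H\"older continuous. We also write $\psi$ for its pull-back. The function $\max(\psi,-2a)$ is $Ca^2$-regular.

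We apply Proposition \ref{main}, with $L=Ca^4$, to
\[
u=u_{2a},\qquad v=2u_a+2\max(\psi,-2a).
\]
Since $u\geq-2a$ and $u_a\leq0$, we have $\psi>-a$ on $U$. There
\[
\om_v+2(d\eta)^{1,1}\geq-\om+2(\ddc\psi+\alpha^{1,1})\geq\om .
\]
Hence $u_{2a}\geq2u_a+2\psi-C\log a$. Dividing by $2a$ and summing over the successive values of $a$ gives
\begin{equation}\label{rateB}
0\leq f_a-f\leq C\,\frac{|\psi|+\log a}{a}.
\end{equation}
Each $f_a$ is continuous and has compact support, and $f<0$ by the maximum principle. This proves (i).

\smallbreak
(ii) If $x\notin\pi^{-1}(\Sigma)$, then \eqref{start} and \eqref{rateB} show that \eqref{well} applies for $\delta$ small and $t$ large. In particular every compact irreducible subvariety of $Y$ of positive dimension lies over $\Sigma$. Let $W=\pi^{-1}(V)$. Its Cartan--Remmert reduction $W\to W_0$ is then an isomorphism outside $\pi^{-1}(\Sigma)$, and it extends to a proper modification $Y\to Y_0$ of a normal space. We must show that $Y_0$ is Stein. Note that psh functions on $Y$ are constant on the fibres and descend to psh functions on $Y_0$.

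Let $\tau\geq1$ be the pull-back to $W$ of a continuous strictly psh exhaustion of $W_0$. Choose a neighborhood $V'\Subset V$ of $\Sigma$ and set $W'=\pi^{-1}(V')$. Let $x\in\pi^{-1}(\Sigma)$. For $t$ large, \eqref{start} and \eqref{rateB} show that $f$ maps $\partial W'$ properly to $[-\frac12,0)$. So there is a convex increasing function $h:[-1,0)\to[0,\infty)$ with
\[
h(-1)=0,\qquad\lim_{s\to0}h(s)=\infty,\qquad h(f)>\tau\ \text{ on }\partial W'.
\]
Define $p_x=\max(h(f),\tau)$ on $W'$ and $p_x=h(f)$ elsewhere. This is a locally bounded psh function, and by (i) it is an exhaustion. On the fibre of $Y\to Y_0$ through $x$ we have $f=-1$. By upper semicontinuity $p_x=\tau$ near that fibre. (If $\Sigma$ is empty, $-\log(-f)$ is an exhaustion.)

A countable sum of these functions, with sufficiently small positive coefficients, is a real-valued strictly psh exhaustion of $Y_0$. A complex space with such a function, continuous or not, is Stein \cite{FN80}.

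\smallbreak
(iii) An infinite chain prevents holomorphic convexity, since holomorphic functions are constant on it. Conversely, let $[\alpha^{1,1}]=P+[N]$ be the Zariski decomposition \cite{Bo04}, and let $E$ be the union of the curves on which the nef and big class $P$ has degree zero. It contains the support of $N$, and it is negative definite by the Hodge index theorem. By \cite{CT15}, $P$ contains a K\"ahler current that is smooth outside $E$. We may therefore choose $\psi$ with $\Sigma\subset E$.

By Grauert's criterion, $E$ is the exceptional set of a strongly pseudoconvex neighborhood $V$. Napier \cite[\S6]{Na90} proved that a covering of such a surface is holomorphically convex when the inverse image of the exceptional curve is, that is, when this inverse image contains no infinite chain. Now (ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\Psi'$ be the pull-back of the exhaustion of $Y'$, and take $\Psi=\max(\Psi'-c,-1)$ with $c$ so large that $\Psi=-1$ on $K_0$. Let $\eta$ be a taming form on $\{\Psi<1\}$ with $|\eta|=o(r)$. The first step is to show that
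\begin{equation}\label{radius}
r\leq Ca^{1/4}\qquad\text{on }\{u_a\leq-1\}.
\end{equation}

We use a weighted estimate of Agmon type. Put $F=\max(-f_a,0)$, which has compact support in $\{\Psi\leq0\}$, and $\Theta=\om/a+\ddc f_a\geq0$. Let $b\geq2$, $k\geq3$ and $A=2b^2+2$. After adding a constant to $r$ we may assume that $|\eta|\leq\eps r$, with $\eps$ as small as we please. Suppose for a moment that $f_a$ is smooth, and set
\[
\xi=r^bF^{k-1}d^cF+Ar^{b-2}F^k\eta,\qquad \zeta=b\,d^cr+Ak\,\eta/r .
\]
On $\{F>0\}$ the $(1,1)$-part of $d\xi$ is that of
\[
r^bF^{k-1}\ddc F+r^bF^{k-2}\,dF\wedge\Bigl((k-1)d^cF+\frac Fr\zeta\Bigr)
+Ar^{b-2}F^k\Bigl(d\eta+\frac{b-2}{r}\,dr\wedge\eta\Bigr).
\]
By \eqref{square} this is at least
\[
-r^bF^{k-1}\Theta+\bigl(A-Ab\eps-(b+Ak\eps)^2\bigr)r^{b-2}F^k\om .
\]
For $\eps$ small the coefficient in parentheses exceeds $1$. So for every closed positive $(n-1,n-1)$-current $T$, Stokes' theorem gives
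\[
\int r^{b-2}F^k\,\om\wedge T\leq\int r^bF^{k-1}\,\Theta\wedge T .
\]
By approximation this holds without the smoothness assumption.

Fix $b\geq2n+2$ and apply this inequality $n$ times, replacing one factor $\om$ by $\Theta$ at each step. We obtain
\[
\int r^{b-2n}F^{n+2}\om^n\leq\int r^bF^2\,\Theta^n\leq C_b .
\]
The last bound holds because $F^2\Theta^n$ is carried by $K_0$, by Lemma \ref{env}(ii), and the $f_a$ are uniformly bounded near $K_0$. If $u_a(y)\leq-1$, then by Lemma \ref{env}(iii) we have $F\geq ca^{-5}$ on a ball of radius $ca^{-4}$ about $y$. Hence $r(y)^{b-2n}\leq C_b'\,a^{13n+10}$. Taking $b$ large proves \eqref{radius}.

Now apply Proposition \ref{main} to $u=u_{2a}$ and $v=2u_a$. We have $\om_v+2(d\eta)^{1,1}\geq\om$, and by \eqref{radius} we may take $\Lambda=Ca^{1/4}$. Thus $u_{2a}\geq2u_a-Ca^{1/2}\log a$, and summing gives
\begin{equation}\label{rateC}
0\leq f_a-f\leq Ca^{-1/3}.
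\end{equation}
Therefore $f$ is continuous, and $\{f<-\delta\}$ is relatively compact for every $\delta>0$. By the maximum principle, $f<0$ on the component of $\{\Psi<0\}$ that contains $x$.

These components exhaust $Y$ as $c\to\infty$. So we can choose inductively an exhaustion of $Y$ by compact sets $K_j$, $j\geq1$, continuous psh functions $f^{(j)}$ on $Y$, and numbers $\delta_j>0$, such that $f^{(j)}\leq-2\delta_j$ on $K_j$ and $f^{(j)}\geq-\delta_j$ outside $K_{j+1}$. The locally finite sum
\[
\sum_j\max\bigl(f^{(j)}/\delta_j+2,\,0\bigr)
\]
is a continuous psh exhaustion of $Y$.

Finally, \eqref{start} and \eqref{rateC} show that \eqref{well} applies at every point $x$ when $t$ is large. Adding countably many of the $p_x$ with small coefficients makes the exhaustion strictly psh. Hence $Y$ is Stein \cite{Nar62}.
\end{proof}

For the two remaining corollaries we recall the standard passage from bounded cohomology to bounded primitives.

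\begin{Lem}\label{bounded}
Let $\alpha$ be a closed $2$-form on $X$ that is exact on $\wt X$, and let $\Gamma\subset\pi_1(X)$ be a subgroup on which the corresponding class in $H^2(\pi_1(X),\R)$ is bounded. Then $\alpha$ has a bounded primitive on $\Gamma\cdot K$ for every compact $K\subset\wt X$.
\end{Lem}

\begin{proof}
Write $\alpha=d\eta_0$ on $\wt X$ and $\gamma_*\eta_0-\eta_0=dh_\gamma$ for $\gamma\in\Gamma$. The constants $c(\gamma,\delta)=h_\gamma+\gamma_*h_\delta-h_{\gamma\delta}$ represent the class up to sign. We may thus choose the $h_\gamma$ so that $c$ is bounded. Take a compactly supported $\theta$ with $\sum\gamma_*\theta=1$ near $\Gamma\cdot K$, and put $\eta=\eta_0+d\sum(\gamma_*\theta)h_\gamma$. Near $\gamma K$ we have
\[
\eta=\gamma_*\Bigl(\eta_0+d\sum_\delta(\delta_*\theta)\bigl(h_\delta-c(\gamma,\delta)\bigr)\Bigr),
\]
which is bounded independently of $\gamma$.
\end{proof}

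\begin{proof}[Proof of Corollary \ref{relhyp}]
Since $\pi_2(X)=0$ we have $H^2(X,\R)=H^2(\pi_1(X),\R)$. Let $M\subset H^2(X,\R)$ be Poincar\'e dual to the image of $\bigoplus H_2(P_i,\R)$. A class in $M^\perp$ restricts to zero on each $P_i$, so it comes from relative cohomology. For a relatively hyperbolic pair every relative class of degree two is bounded \cite{Fr18}. By Lemma \ref{bounded}, all classes in $M^\perp$ are hyperbolic on $\wt X$.

The projection of $M^\perp$ to $H^{1,1}(X,\R)$ is the orthogonal complement there of the negative definite space $M\cap H^{1,1}$. It therefore contains a class of positive square, and this class or its negative is big. Since $H_2(\wt X)=0$ there are no compact curves in $\wt X$. Theorem B(iii) shows that $\wt X$ is Stein.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixed}]
Let $Y'$ be the covering defined by the intersection of the kernels of all representations in ${\rm GL}_N(\C)$. It is holomorphically convex \cite[Theorem 1.2]{BBT24}, so it has a smooth psh exhaustion. Any compact subset of $Y'$ lies in a smoothly bounded, connected, relatively compact domain $D$. The image of $\pi_1(D)$ in $\pi_1(X)$ is a finitely generated subgroup of $\ker\rho$, hence lies in a hyperbolic subgroup $\Gamma$. All of $H^2(\Gamma,\R)$ is bounded \cite{Mi01}. By Lemma \ref{bounded}, $\om$ has a bounded primitive on one component of the inverse image of $D$ in $\wt X$, and by translation on all of them. Theorem C applies.
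\end{proof}

\section{Further directions}

When $Y'=X$, the proof of Theorem C produces a bounded psh exhaustion function. There is none on $\C^n$, so the condition $o(r)$ is the limit of this argument. For a primitive of linear growth, the loss in Proposition \ref{main} at distance $R$ is at least of order $R^2$. To absorb it one would need $\om$-psh functions that grow faster than this.

\begin{Quest}
Is $Y$ Stein if $\om$ has a primitive of linear growth?
\end{Quest}

If $X$ is aspherical, Stokes' theorem excludes compactly supported cycles on $\wt X$. It does not exclude cycles of finite mass unless the growth of the primitive is controlled.

\begin{Quest}
Can the universal covering of an aspherical compact K\"ahler manifold carry a cycle of finite mass? In Theorem A, may ``finite mass'' be replaced by ``compact support''?
\end{Quest}

A negative answer to the first question, or a positive answer to the second, would extend Corollary \ref{npc} to all aspherical compact K\"ahler manifolds.

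\end{document}
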